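\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Chat}{\hat{\mathbb C}}
\newcommand{\Loop}{\mathit{Loop}}
\newcommand{\PP}{\mathbf P}
\newcommand{\M}{\mathcal M}
\newcommand{\Sc}{\mathcal S}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\err}{err}

\title{The Schwarzian measure as a scaling limit of SLE loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

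\begin{abstract}
We prove that the Schwarzian measure on circle diffeomorphisms is a scaling limit of random simple closed curves in the hyperbolic disc. The curve is an SLE$_\kappa$ loop conditioned to lie at conformal distance $\tau$ from the ideal boundary, and $\kappa$ and $\tau$ tend to $0$ proportionally. Infinitesimal conformal restriction enters twice. It identifies the conditioned loop exactly, with a Virasoro character as partition function, and in the limit it becomes the change of variables formula of the Schwarzian measure.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{MSY}, Maldacena, Stanford and Yang reduced Jackiw--Teitelboim gravity to a sum over closed curves near the ideal boundary of the hyperbolic disc $\D$. To first order in a small cutoff $\tau$, such a curve has the form
\begin{equation}\label{eq:JT}
\theta\longmapsto \big(1-\tau\phi'(\theta)\big)\,e^{i\phi(\theta)}
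\end{equation}
for a circle diffeomorphism $\phi$. The sum then becomes the formal \emph{Schwarzian measure}
\begin{equation}\label{eq:formal}
\exp\left(-\frac{T}{4\pi}\int_0^{2\pi}\Big(\Big(\frac{\phi''}{\phi'}\Big)^2-\phi'^2\Big)\dd\theta\right)\prod_\theta\frac{\dd\phi(\theta)}{\phi'(\theta)},
\end{equation}
taken modulo M\"obius maps. Stanford and Witten \cite{SW} computed its partition function. Bauerschmidt, Losev and Wildemann \cite{BLW} constructed it rigorously from the Malliavin--Shavgulidze measure, following \cite{BAK,BS}.

The passage from random curves to \eqref{eq:formal} is less well understood. Kitaev and Suh \cite{KS} and Yang \cite{Y} use Brownian loops, which intersect themselves and do not bound a region. Stanford and Yang \cite{SY} proposed self-avoiding loops instead, and Ferrari \cite{Fe} proposed boundaries of immersed discs. Both argue that \eqref{eq:formal} should emerge for long curves. We know of no model of simple curves for which such a limit has been proved.

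A second question comes from the Loewner energy $I^L$, which is the action functional of the SLE loop measure \cite{CW}. Vargas Pallete, Wang and Wolfram \cite{VWW} showed that the action in \eqref{eq:formal} is a derivative of $I^L$. Their identity concerns smooth curves, which are negligible for both measures. It leaves open whether the measures themselves are related.

We answer both questions by obtaining \eqref{eq:JT} and \eqref{eq:formal} from the SLE loop measure. The model is as follows.
\begin{itemize}
\item The curve $\gamma$ is sampled from Zhan's SLE$_\kappa$ loop measure in $\D$. This measure lives on Jordan curves and is invariant under hyperbolic isometries.
\item The region between $\gamma$ and $S^1$ is the image of $\{e^{-\tau}<|z|<1\}$ under a conformal map $\Phi$. We call $\tau$ the \emph{modulus} of $\gamma$. The capacity $2\pi/\tau$ plays the role of the length; a circle of modulus $\tau$ has hyperbolic length $2\pi/\sinh\tau$.
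\item The two boundary values of $\Phi$ give a diffeomorphism and a parametrization of the curve, by $\Phi(e^{i\theta})=e^{i\phi(\theta)}$ and $\Phi(e^{-\tau+i\theta})=\gamma(\theta)$.
\item We write $\PP_\tau$ for the law of $\gamma$ conditioned to surround $0$ and to have modulus $\tau$. We \emph{center} $\gamma$ by a M\"obius map, so that $\int_0^{2\pi} e^{i\phi}\dd\theta=0$.
\end{itemize}

\begin{thm}[See Theorem~\ref{thm:main}]\label{thm:intro}
Let $\kappa,\tau\to0$ with $4\tau/\kappa\to T\in(0,\infty)$. Sample $\gamma$ from $\PP_\tau$ and center it. Then $\phi$ converges in law, in the Sobolev space $W^{1,2}$, to the centered Schwarzian probability measure with parameter $T$. Moreover, in probability,
$$\frac1\tau\Big\|\gamma-(1-\tau\phi')e^{i\phi}\Big\|_{L^2(\dd\theta)}\longrightarrow0 .$$
\end{thm}

The bilocal observables of the Schwarzian theory converge as well (Corollary~\ref{cor:bilocal}). Weighting the loop by a power of its conformal radius gives the Malliavin--Shavgulidze measure in the limit (Proposition~\ref{prop:weighted}). Our model is not the one in \cite{SY}, where $\kappa=8/3$ is fixed, the natural length is prescribed, and a pressure pushes the curve outwards. Here the conformal anomaly takes the place of the pressure. We do not prove convergence for the model of \cite{SY}.

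Our main tool is the infinitesimal conformal restriction formula of Gordina, Qian and Wang \cite{GQW}, found independently by Baverez and Jego \cite{BJ1}. It expresses the divergence of a conformal vector field for the SLE loop measure through the Schwarzian derivative of the Riemann map of the loop. For a loop near $S^1$, this Schwarzian derivative is approximately linear in the height of the loop above $S^1$, and the formula turns into the integration by parts formula of \eqref{eq:formal}.

That observation alone gives neither tightness nor the value of $T$, since part of the capacity could sit in thin or oscillating parts of the curve. We rule this out with an exact description of $\PP_\tau$, which also comes from infinitesimal restriction. Below, $c$ is the central charge, $\PP$ is the law of the shape of the SLE$_\kappa$ loop in $\C\setminus\{0\}$, and $\vartheta$ is the electrical thickness.

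\begin{thm}[See Theorem~\ref{thm:exact}]\label{thm:intro_exact}
Let $\kappa\in(0,4]$ and $\tau>0$. For a loop $\hat\gamma$, let $\eta$ be its exterior equipotential at level $\tau$. Weight $\PP(\dd\hat\gamma)$ by
$$\exp\Big(\frac{26-c}{24}I^L(\eta)+2\vartheta(\eta)\Big)\prod_{n\ge1}(1-e^{-2n\tau})$$
and map the interior of $\eta$ conformally onto $\D$, fixing $0$. Then the image of $\hat\gamma$ has law $\PP_\tau$. Its conformal radius at $0$ has the law of $e^{-\tau-\vartheta}$ under $\PP$.
\end{thm}

Several ingredients have antecedents. Baverez and Jego \cite{BJ2} derived the integration by parts formula with central charge $26-c$ for the welding of the SLE loop. Lemma~\ref{lem:ghost} is a finite-dimensional form of their ghost computation, and we apply it to an equipotential as well as to the loop. Airault and Malliavin \cite{AM} related such formulas to Kirillov's representation \cite{Ki}, and the fact that they determine moments was used in \cite{CP,BJ1}. The reproducing kernel in Lemma~\ref{lem:kernel} goes back to Kirillov and Yuriev \cite{KY}. For the loops of a simple conformal loop ensemble, the last assertion of Theorem~\ref{thm:intro_exact} was obtained from Liouville quantum gravity by Ang, Remy and Sun \cite{ARS}. Other recent exact results on SLE loops in the disc are in \cite{JSW,MKS}. We take the law of $\vartheta$ from Ang, Cai, Sun and Wu \cite{ACSW}.

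In physics, the scaling in Theorem~\ref{thm:intro} is the one by which Mertens, Turiaci and Verlinde \cite{MTV} pass from two-dimensional conformal field theory to the Schwarzian theory. Alekseev and Shatashvili \cite{AS} studied the corresponding limit of Virasoro characters. Our two theorems realize this limit at the level of measures.

\section{Preliminaries}

\subsection{SLE loop measure}

Let $\kappa\in(0,4]$, $c=(6-\kappa)(3\kappa-8)/(2\kappa)$ and $\hat c=26-c$. We write $\mathcal B_D(K_1,K_2)$ for the mass of the Brownian loops in $D$ that meet both $K_1$ and $K_2$, and $\Lambda^*(K_1,K_2)$ for its renormalized version in $\Chat$ \cite{FL}. Suppose that $D$ is a Jordan domain and that a Jordan curve $\gamma$ separates a compact set $K\subset D$ from $\partial D$. A loop meeting $K$ and $\partial D$ also meets $\gamma$, so
\begin{equation}\label{eq:BL}
\mathcal B_D(\gamma,K)=\Lambda^*(\gamma,K)-\Lambda^*(\partial D,K).
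\end{equation}

Let $\mu$ be the SLE$_\kappa$ loop measure on $\Chat$ \cite{Z}. It is M\"obius invariant, and the family
\begin{equation}\label{eq:restriction}
\dd\mu_D=\mathbf 1_{\{\gamma\subset D\}}\exp\Big(\frac c2\Lambda^*(\gamma,\Chat\setminus D)\Big)\dd\mu
\end{equation}
is conformally invariant. The loops that go around a given round annulus have positive mass \cite{CW}.

Let $\Loop$ be the set of Jordan curves separating $0$ from $\infty$. For $\gamma\in\Loop$ with complementary components $\Omega\ni0$ and $\Omega^*\ni\infty$, let
$$f:\D\to\Omega,\quad f(z)=e^{s}(z+a_2z^2+a_3z^3+\cdots),\qquad g:\Chat\setminus\overline\D\to\Omega^*$$
be conformal, with $s\in\R$ and $g(\infty)=\infty$. The \emph{electrical thickness} is $\vartheta=\log|g'(\infty)|-s\ge0$. A \emph{shape} is a loop modulo dilations; it is determined by $(a_n)$. We normalize $\mu$ so that $\mu=\dd s\otimes\PP$ on $\Loop$, where $\PP$ is a probability measure on shapes. It is invariant under rotations and under $z\mapsto1/z$.

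\begin{thm}[See \cite{ACSW}]\label{thm:thickness}
For $\lambda<1-\kappa/8$, put $\omega_\lambda=\pi\sqrt{(1-\kappa/4)^2+\lambda\kappa/2}$. Then
$$\int e^{\lambda\vartheta}\,\dd\PP=\frac{\sin\omega_0}{\omega_0}\,\frac{\omega_\lambda}{\sin\omega_\lambda}.$$
\end{thm}

\subsection{Conformal variations}

We write $\Sc$ for the Schwarzian derivative and $\Res$ for the residue at $0$, and we set $P_k=\Res(z^{1-k}\Sc[f^{-1}])$.

Let $\chi_t$ be a smooth family of conformal maps near $\gamma$, with $\chi_0=\mathrm{id}$ and with velocity $\dot\chi_0=w$ a Laurent polynomial. We write $\delta_w$ for the derivative at $t=0$ of a function of $\chi_t(\gamma)$. For $k\ge0$, put
$$D_k=\tfrac12(\delta_w-i\,\delta_{iw}),\qquad w=z^{1-k}.$$
Here we use maps that are conformal near $\overline{\Omega^*}$ and fix $\infty$. A Laurent polynomial $v$ is \emph{tangential} if $v(z)/z$ is imaginary on $S^1$.

We use three known variational formulas. The first is that of Duren and Schiffer (see \cite{CP}):
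\begin{equation}\label{eq:DS}
\delta_wf=w\circ f-\tilde v f'.
\end{equation}
Here $\tilde v$ is the unique tangential Laurent polynomial for which the right-hand side vanishes at $0$ and has a real derivative there. The second \cite{TT,W,SuW} says that on analytic loops
\begin{equation}\label{eq:varI}
D_kI^L=-2P_k .
\end{equation}
The third is infinitesimal conformal restriction.

\begin{thm}[See {\cite[Prop.\,3.1]{GQW}}]\label{thm:GQW}
Let $K\subset\Omega$ be a closed disc around $0$, and let $\chi_t$ be conformal on $\Chat\setminus K$. Then
$$\frac{\dd}{\dd t}\Big|_{t=0}\Lambda^*\big(\chi_t(\gamma),\Chat\setminus\chi_t(\Chat\setminus K)\big)=\frac13\Re\Res\big(w\,\Sc[f^{-1}]\big).$$
\end{thm}

A \emph{test function} is a bounded function on $\Loop$ with two properties. It vanishes unless $(s,\vartheta)$ lies in a compact set. It is $C^1$ along the deformations in question, with a bounded derivative that depends linearly on the velocity. Smooth functions of $s$, $\vartheta$ and finitely many $a_n$, with such a support, are examples. For a test function $F$ we may differentiate \eqref{eq:restriction} under the integral, which gives \cite[Prop.\,1.2]{GQW}
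\begin{equation}\label{eq:IBP}
\int D_kF\,\dd\mu=\frac c{12}\int P_kF\,\dd\mu .
\end{equation}

\subsection{Loops in the disc}

For a Jordan curve $\gamma\subset\D$, define $\tau$, $\Phi$, $\phi$ and $\gamma(\theta)$ as in the introduction. The map $\Phi$ is unique up to a rotation of its argument, which we always choose uniformly at random. By reflection, $\phi$ is analytic. If $\psi$ preserves $S^1$ and is conformal near the closed region between $\gamma$ and $S^1$, then $\psi(\gamma)$ has the same modulus as $\gamma$, and its uniformizing map is $\psi\circ\Phi$. If $\gamma$ surrounds $0$, we put $\rho=-s>0$.

Let $\bary(\phi)\in\D$ be the conformal barycenter \cite{DE} of the image of $\dd\theta/2\pi$ under $e^{i\phi}$. It commutes with M\"obius maps of $\D$ and depends continuously on $\phi$. The \emph{centered} loop $\gamma^\circ$ is the image of $\gamma$ under $z\mapsto(z-b)/(1-\bar bz)$, where $b=\bary(\phi)$. Its diffeomorphism is denoted by $\phi^\circ$.

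We fix a radial function $\varpi\ge0$ on $\D$ that is continuous, compactly supported, and has integral $1$ for the hyperbolic area $4(1-|z|^2)^{-2}\dd^2z$. The norm $\|\cdot\|$ is that of $L^2(\dd\theta/2\pi)$.

\subsection{Schwarzian measure}

Let $B$ be a Brownian bridge on $[0,2\pi]$ with variance parameter $2\pi/T$, and let $\Theta$ be an independent uniform angle. The Malliavin--Shavgulidze measure $\mathbb W_T$ is the law of
$$\phi(\theta)=\Theta+2\pi\int_0^\theta e^{B}\Big/\int_0^{2\pi}e^{B}.$$
The rigorous form of \eqref{eq:formal} is
$$\dd\M_T=e^{\frac T2(\|\phi'\|^2-1)}\,\dd\mathbb W_T.$$
Both measures are invariant under rotations of $\theta$. Put $\Sch\psi=\Sc\psi+\frac12(\psi'^2-1)$, and define a measure $H_\phi$ on the circle by
$$H_\phi(V)=\frac T{2\pi}\int_0^{2\pi}V(\phi)\,\phi'^2\,\dd\theta .$$
Its density with respect to $\dd x/2\pi$ is $T\phi'\circ\phi^{-1}$.

\begin{thm}[See \cite{BLW}]\label{thm:BLW}
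For every smooth orientation-preserving circle diffeomorphism $\psi$, every $F\ge0$ and every $\beta>0$,
\begin{align}
\int F(\psi\circ\phi)\,e^{H_\phi(\Sch\psi)}\,\dd\M_T&=\int F\,\dd\M_T,\label{eq:S1}\\
\int e^{-\beta H_\phi(1)}\,\dd\M_T&=e^{-\beta T}\frac{\pi\sqrt{1-2\beta}}{\sin(\pi\sqrt{1-2\beta})},\label{eq:S2}\\
\int\varpi(\bary(\phi))\,\dd\M_T&=\frac T{2\pi}.\label{eq:S3}
\end{align}
\end{thm}

These are the change of variables formula, the orbital partition function and the partition function of \cite{BLW}. We have put $\sigma^2=4\pi^2/T$, divided the measure by $e^{T/2}/(\sqrt{2\pi}\sigma)$, and normalized the Haar measure of the M\"obius group by hyperbolic area.

\begin{df}
The \emph{centered Schwarzian probability measure} $\mathbb S_T$ is the law of $\phi^\circ$ under $\frac{2\pi}T\varpi(\bary(\phi))\,\dd\M_T$.
\end{df}

By \eqref{eq:S1}, $\M_T$ is M\"obius invariant. Hence $\mathbb S_T$ does not depend on $\varpi$, and it represents the normalized quotient of $\M_T$ by the M\"obius group.

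\section{SLE loop measure at fixed modulus}

In this section we prove Theorem~\ref{thm:intro_exact}. We first write infinitesimal restriction in the disc. We then transport it to the whole plane, where it determines the measure.

\subsection{Infinitesimal conformal restriction in the disc}

\begin{prop}\label{prop:disc}
Let $J$ be a relatively compact Borel subset of $(0,\infty)$. The restriction $\mu_J$ of $\mu_\D$ to $\Loop\cap\{\tau\in J\}$ is finite. For every tangential $v$ and every test function $F$,
\begin{equation}\label{eq:disc}
\int\delta_vF\,\dd\mu_J=\frac c6\int\Re\Res\big(v\,\Sc[f^{-1}]\big)\,F\,\dd\mu_J .
\end{equation}
\end{prop}

\begin{proof}
The loops in question lie in a disc $r\D$ with $r<1$, by Gr\"otzsch's theorem, and their diameters are bounded below. So their $\mu$-mass is finite. By \eqref{eq:BL},
$$\Lambda^*(\gamma,\Chat\setminus\D)=\Lambda^*(rS^1,\Chat\setminus\D)-\mathcal B_{\Omega^*}(rS^1,\Chat\setminus\D).$$
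The last term is bounded, because each passage of a Brownian loop from $rS^1$ to $S^1$ hits $\gamma$ with probability bounded below. Hence $\mu_J$ is finite.

Let $\psi_t$ be the flow of $v$; it preserves $\tau$. By Koebe's theorem, a small closed disc $K$ around $0$ lies inside every loop in the support of $F$. Put $K_t=\D\setminus\psi_t(\D\setminus K)$. By \eqref{eq:restriction}, $\dd\mu_{\D\setminus K}=e^{\frac c2\mathcal B_\D(\gamma,K)}\dd\mu_\D$ on the loops that avoid $K$. Conformal invariance gives, for small $t$,
$$\int F(\psi_t\gamma)\,\dd\mu_J=\int F(\gamma)\exp\Big(\frac c2\big[\mathcal B_\D(\gamma,K_t)-\mathcal B_\D(\psi_t^{-1}\gamma,K)\big]\Big)\dd\mu_J .$$
By conformal welding, there is a smooth family of conformal maps $u_t$ on $\D$, with $u_0=\mathrm{id}$, such that $\chi_t=u_t\circ\psi_t$ extends conformally to $\Chat\setminus K$. Conformal invariance of Brownian loops and \eqref{eq:BL} give
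$$\mathcal B_\D(\psi_t\gamma,K_t)=\Lambda^*(\chi_t\gamma,u_tK_t)-\Lambda^*(\chi_tS^1,u_tK_t).$$
We apply Theorem~\ref{thm:GQW} to both terms. The circle contributes $0$, and $\dot\chi_0-v=\dot u_0$ is holomorphic at $0$. So the derivative at $t=0$ is $\frac13\Re\Res(v\,\Sc[f^{-1}])$. By the flow property the same formula holds at nearby times, and it is bounded. Differentiating under the integral gives \eqref{eq:disc}.
\end{proof}

For $n\ge1$ and $v=\alpha z^{1-n}-\bar\alpha z^{1+n}$, write $\delta_v=\alpha Y_n+\bar\alpha\overline{Y_n}$. Then \eqref{eq:disc} reads
\begin{equation}\label{eq:discY}
\int Y_nF\,\dd\mu_J=\frac c{12}\int P_nF\,\dd\mu_J .
\end{equation}

\subsection{Kirillov's vector fields}

In the rest of this section, $n\in\{1,2\}$. For $\gamma\in\Loop$, define $R_{n,k}$ by
\begin{equation}\label{eq:Rdef}
z^{1-n}f'(z)=\sum_{k=0}^nR_{n,k}\,f(z)^{1-k}+O(z^2).
\end{equation}
Explicitly,
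$$R_{1,1}=e^s,\quad R_{1,0}=2a_2,\qquad R_{2,2}=e^{2s},\quad R_{2,1}=3a_2e^s,\quad R_{2,0}=4a_3-a_2^2 .$$
Put $q_n=R_{n,0}$ and $p_n=\Res(z^{1-n}\Sc f)$, so that $p_1=0$ and $p_2=6(a_3-a_2^2)$. The chain rule for $\Sc$ gives
\begin{equation}\label{eq:RP}
\sum_kR_{n,k}P_k=-p_n .
\end{equation}

Let $\mathcal P=\C[a_2,a_3,\dots]$, graded by $\deg a_j=j-1$. Kirillov's derivations $K_{\pm n}$ of $\mathcal P$ are defined by
$$K_nf=z^{1+n}f',\qquad K_{-n}f=z^{1-n}f'-\sum_kR_{n,k}f^{1-k}.$$
They change the degree by $\mp n$. Set $X_n=-\sum_kR_{n,k}D_k$. In \eqref{eq:DS}, the velocity $w=-\alpha\sum_kR_{n,k}z^{1-k}$ corresponds to $\tilde v=-\alpha z^{1-n}+\bar\alpha z^{1+n}$. Hence, for $P,Q\in\mathcal P$,
\begin{equation}\label{eq:X}
X_ns=0,\qquad X_n(P\overline Q)=(K_{-n}P)\overline Q-P\,\overline{K_nQ}.
\end{equation}
The derivative $D_k\log|g'(\infty)|$ equals $\frac12$ for $k=0$ and vanishes for $k\ge1$. Together with \eqref{eq:varI} and \eqref{eq:RP}, this gives
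\begin{equation}\label{eq:XI}
X_n\vartheta=-\tfrac12q_n,\qquad X_nI^L=-2p_n .
\end{equation}

\begin{lem}\label{lem:ghost}
We have $\sum_kD_kR_{n,k}=-\frac{26}{12}p_n-q_n$.
\end{lem}

\begin{proof}
The action of dilations and rotations gives $D_0s=\frac12$ and $D_0a_j=-\frac{j-1}2a_j$. From $X_1s=0$, $X_1a_2=3a_3-2a_2^2$ and $X_2s=0$, we obtain in turn
$$e^sD_1s=-a_2,\qquad e^sD_1a_2=3a_2^2-3a_3,\qquad e^{2s}D_2s=\tfrac72a_2^2-2a_3 .$$
For $n=1$ the sum is $-a_2-a_2=-q_1$. For $n=2$ it is
$$(7a_2^2-4a_3)+(6a_2^2-9a_3)-q_2=-13(a_3-a_2^2)-q_2.\qedhere$$
\end{proof}

For $h\ge1$, put
$$b_n^h=\frac{\hat c}{12}p_n+hq_n,\qquad L_{-n}=K_{-n}+b^h_n.$$
By \cite{Ki}, the operators $K_1,K_2,L_{-1},L_{-2}$ generate a representation of the Virasoro algebra on $\mathcal P$ with central charge $\hat c$, in which $1$ is a highest weight vector of weight $h$. The Verma module with $\hat c>1$ and $h>0$ is irreducible \cite{KR}, and it has the same graded dimension as $\mathcal P$. So $\mathcal P$ is this irreducible module. In particular, $L_{-1}\mathcal P+L_{-2}\mathcal P$ contains every homogeneous polynomial of positive degree.

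\begin{lem}[Compare \cite{AM,BJ1,BJ2}]\label{lem:unique}
Let $\nu$ be a rotation-invariant probability measure on shapes, and suppose that $\dd s\otimes\nu$ satisfies \eqref{eq:IBP} for $k=1,2$. Let $\nu_h$ be the probability measure proportional to $e^{-2(h-1)\vartheta}\nu$. Then the inner product of $L^2(\nu_h)$ is positive definite on $\mathcal P$, and
\begin{equation}\label{eq:adjoint}
(L_{-n}P,Q)=(P,K_nQ).
\end{equation}
Moreover, $\nu=\PP$.
\end{lem}

\begin{proof}
Formula \eqref{eq:IBP} also holds for $k=0$, by invariance. We apply it to $R_{n,k}F$ and sum over $k$. By Lemma~\ref{lem:ghost} and \eqref{eq:RP},
$$\int\big(X_nF+b_n^1F\big)\,\dd s\,\dd\nu=0 .$$
Take $F=\chi(s)\chi(\vartheta/R)\,e^{-2(h-1)\vartheta}P\overline Q$, where $\chi\ge0$ is a smooth cutoff equal to $1$ near $0$. Polynomials are bounded on shapes, and so is $X_n\vartheta$. Letting $R\to\infty$ and using \eqref{eq:X} and \eqref{eq:XI}, we get \eqref{eq:adjoint}. The null space of the inner product is then a proper submodule, so it is zero.

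Different degrees are orthogonal by rotation invariance. By induction on the degree, \eqref{eq:adjoint} with $h=1$ determines every moment $\int P\overline Q\,\dd\nu$. The coefficients $a_j$ are bounded, so these moments determine $\nu$. Since $\PP$ satisfies the hypotheses, $\nu=\PP$.
\end{proof}

\subsection{Character formula}

For an analytic loop, set $E^h=\exp\big(\frac{\hat c}{24}I^L+2h\vartheta\big)$. By \eqref{eq:XI},
\begin{equation}\label{eq:XE}
X_nE^h=-b_n^hE^h .
\end{equation}
Let $\pi_h$ be the probability measure proportional to $e^{-2(h-1)\vartheta}\PP$. Let $(e_j)$ be a basis of $\mathcal P$ that is homogeneous and orthonormal in $L^2(\pi_h)$.

\begin{lem}\label{lem:kernel}
For every analytic loop, $E^h=\sum_j|e_j|^2$. For fixed $r<1$, both $I^L$ and $\vartheta$ are bounded on the loops of the form $f(rS^1)$.
\end{lem}

\begin{proof}
We may take $s=0$. Define a vector $\lambda$ and the Grunsky matrix $Z$ by
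\begin{gather*}
\log\frac{f(z)}z=\sum_{k\ge1}\lambda_k\frac{z^k}{\sqrt k},\\
\log\frac{f(z)-f(\zeta)}{z-\zeta}=\log\frac{f(z)}z+\log\frac{f(\zeta)}\zeta-\sum_{k,l\ge1}Z_{kl}\frac{z^k\zeta^l}{\sqrt{kl}} .
\end{gather*}
Then $\lambda_k$ and $Z_{kl}$ belong to $\mathcal P$ and have degrees $k$ and $k+l$. For univalent $f$, the operator norm of $Z$ is at most $1$. For analytic loops we claim that
\begin{equation}\label{eq:grunsky}
I^L=-12\log\det(1-\bar ZZ),\qquad \vartheta=\Re\ \lambda^{\mathsf T}(1-\bar ZZ)^{-1}(\bar\lambda-\bar Z\lambda).
\end{equation}
The first formula is in \cite{TT,W}. For the second, define Faber polynomials $F_k$ in $1/w$ by $\log(1-f(\zeta)/w)=-\sum_kF_k(w)\zeta^k/\sqrt k$. They satisfy
$$F_k(f(z))=\frac{z^{-k}}{\sqrt k}-\lambda_k+\sum_lZ_{lk}\frac{z^l}{\sqrt l}.$$
The function $G(w)=\log(w/g^{-1}(w))$ is holomorphic near $\overline{\Omega^*}$, so it has an expansion $G=G(\infty)+\sum_kx_kF_k$. We have $\Re G(\infty)=\vartheta$, and $\Re G\circ f=\log|f|$ on $S^1$. Comparing Fourier coefficients gives $\vartheta=\Re\lambda^{\mathsf T}x$ and $\bar x+Zx=\lambda$. This proves \eqref{eq:grunsky}.

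Replacing $f$ by $f_r(z)=f(rz)/r$ multiplies $\lambda_k$ by $r^k$ and $Z_{kl}$ by $r^{k+l}$. So \eqref{eq:grunsky} and the compactness of the class of normalized univalent functions give the boundedness.

In \eqref{eq:grunsky}, write the real part as a half sum, and take the conjugated quantities from a second function $\tilde f$. This defines $E^h(f,\tilde f)$ for $f$ and $\tilde f$ univalent in a disc of radius greater than $1$. It is holomorphic in $f$ and antiholomorphic in $\tilde f$. The value $E^h(f_r,\tilde f_{r'})$ is a holomorphic function of $r\bar r'$ alone, in a disc of radius greater than $1$. Its Taylor series gives a locally uniformly convergent expansion $E^h=\sum_dE_d$, where $E_d$ is a polynomial of bidegree $(d,d)$ and $E_0=1$. Separating the degrees in \eqref{eq:XE}, we find
$$L_{-n}E_d=\overline{K_n}E_{d+n},$$
where $L_{-n}$ acts on the holomorphic variables and $\overline{K_n}$ on the antiholomorphic ones.

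By \eqref{eq:adjoint}, the polynomials $\sum_{\deg e_j=d}|e_j|^2$ satisfy the same recursion. Also by \eqref{eq:adjoint}, a homogeneous polynomial of positive degree killed by $K_1$ and $K_2$ is orthogonal to itself, hence zero. The two sequences therefore agree, by induction on $d$.
\end{proof}

\begin{cor}\label{cor:character}
Let $\eta=g(e^\tau S^1)$ be the exterior equipotential of a loop at level $\tau$. For every $h\ge1$,
$$\int E^h(\eta)\,\dd\pi_h=\prod_{k\ge1}(1-e^{-2k\tau})^{-1}.$$
\end{cor}

\begin{proof}
The map $z\mapsto1/z$ preserves $\pi_h$ and $E^h$, so we may replace $\eta$ by $f(e^{-\tau}S^1)$. By Lemma~\ref{lem:kernel}, the integral equals $\sum_je^{-2\tau\deg e_j}$.
\end{proof}

\subsection{Conditioning on the modulus}

Fix $\tau>0$. For $\hat\gamma\in\Loop$, let $\eta$ be its exterior equipotential at level $\tau$. Let $u$ map $\D$ conformally onto the interior of $\eta$, with $u(0)=0$ and $u'(0)>0$. Then $\gamma=u^{-1}(\hat\gamma)$ surrounds $0$ and has modulus $\tau$.

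Conversely, given such a $\gamma$, weld $\Chat\setminus\overline\D$ to $\D$ along $\phi$. This produces a map $u$, unique up to a dilation, for which $u\circ\Phi$ extends conformally to $\{|z|>e^{-\tau}\}$ and fixes $\infty$. So $\hat\gamma\mapsto\gamma$ is a bijection from shapes onto the loops of modulus $\tau$ that surround $0$. Comparing conformal radii and capacities gives
\begin{equation}\label{eq:rho}
\rho(\gamma)=\tau+\vartheta(\hat\gamma)-\vartheta(\eta).
\end{equation}

\begin{df}
Let $\PP_\tau$ be the law of $\gamma$ when the shape of $\hat\gamma$ has law
$$\prod_{k\ge1}(1-e^{-2k\tau})\,E^1(\eta)\,\PP(\dd\hat\gamma).$$
This is a probability measure by Corollary~\ref{cor:character}.
\end{df}

\begin{thm}\label{thm:exact}
There is a measure $\zeta$ of full support on $(0,\infty)$ such that $\mu_\D=\int\PP_\tau\,\zeta(\dd\tau)$ on $\Loop$. For every $\tau$, the law of $\rho-\tau$ under $\PP_\tau$ is the law of $\vartheta$ under $\PP$.
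\end{thm}

\begin{proof}
Let $J$ be as in Proposition~\ref{prop:disc}. Consider the measure
$$\dd m=E^1(\eta)^{-1}\,\dd t\,\mu_J(\dd\gamma),\qquad t\in\R,$$
and put $\hat\gamma=u(\gamma)$ with $u'(0)=e^t$. We regard $m$ as a measure on pairs $(\tau,\hat\gamma)$. It is invariant under dilations and rotations of $\hat\gamma$. For a test function $F$ of $\hat\gamma$, which may also depend on $\tau$, set
$$\mathcal E_k(F)=\int\Big(D_kF-\frac c{12}P_k[\hat\gamma]\,F\Big)\dd m .$$
Then $\mathcal E_0=0$. We show that $\mathcal E_1=\mathcal E_2=0$.

A deformation that is conformal outside $\hat\gamma$ and fixes $\infty$ moves $\eta$ by the same map. So $D_k$ acts on functions of $\eta$ as it does on functions of any loop. In particular, multiplying a test function by $R_{n,k}[\eta]$, $u'(0)^{-1}$ or $E^1(\eta)^{-1}$ gives a test function. By \eqref{eq:rho}, $\rho(\gamma)$ is bounded on its support.

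Let $\gamma$ move by the flow $\psi_\epsilon$ of $\alpha z^{1-n}-\bar\alpha z^{1+n}$, with $t$ fixed. Then $\hat\gamma$ moves by $u_\epsilon\circ\psi_\epsilon\circ u^{-1}$, which extends conformally to the exterior of $\hat\gamma$ and fixes $\infty$. Its velocity is therefore holomorphic in $\C\setminus\{0\}$ and is $O(z)$ at $\infty$. Near $0$ it agrees, up to $O(z^2)$, with the pushforward of $\alpha z^{1-n}$ by $u$. By \eqref{eq:Rdef}, it equals $\alpha\sum_kR_{n,k}[\eta]z^{1-k}$. Thus
$$Y_n=\sum_kR_{n,k}[\eta]\,D_k .$$
On functions of $\eta$ this is $-X_n$, so $Y_n\log E^1(\eta)=b_n^1[\eta]$ by \eqref{eq:XE}. The inverse Riemann map of $\gamma$ is that of $\hat\gamma$ composed with $u$, so the chain rule gives
$$P_n[\gamma]=\sum_kR_{n,k}[\eta]\,P_k[\hat\gamma]+p_n[\eta].$$
We now apply \eqref{eq:discY} to $F/E^1(\eta)$ and integrate over $t$. Since $c+\hat c=26$, we obtain
$$\int\Big(\sum_kR_{n,k}[\eta]\Big(D_kF-\frac c{12}P_k[\hat\gamma]F\Big)-\Big(\frac{26}{12}p_n[\eta]+q_n[\eta]\Big)F\Big)\dd m=0 .$$
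By Lemma~\ref{lem:ghost} applied to $\eta$, this says that $\sum_k\mathcal E_k(R_{n,k}[\eta]F)=0$. The coefficient $R_{n,n}[\eta]=u'(0)^n$ is invertible. Taking $n=1$ and then $n=2$ gives $\mathcal E_1=\mathcal E_2=0$.

The image of $E^1(\eta)^{-1}\mu_J$ on shapes is finite, and Lemma~\ref{lem:unique} shows that it is a multiple of $\PP$. Since $J$ is arbitrary, the image of $E^1(\eta)^{-1}\mu_\D$ on pairs $(\tau,\text{shape})$ is a product measure. This is the claimed disintegration. The measure $\zeta$ has full support because $\mu$ charges the loops going around any round annulus.

Finally, \eqref{eq:rho} and Corollary~\ref{cor:character} give, for all $h\ge1$,
\begin{align*}
\int e^{-2(h-1)(\rho-\tau)}\,\dd\PP_\tau&=\prod_{k\ge1}(1-e^{-2k\tau})\int E^h(\eta)\,e^{-2(h-1)\vartheta(\hat\gamma)}\,\dd\PP\\
&=\int e^{-2(h-1)\vartheta}\,\dd\PP .\qedhere
\end{align*}
\end{proof}

\begin{cor}\label{cor:every}
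For every $\tau>0$, the following hold.
\begin{enumerate}
\item Formula \eqref{eq:disc} holds for $\PP_\tau$ whenever $F$ is a smooth function of $\rho$, finitely many $a_j$ and finitely many values $e^{i\phi(\theta_j)}$ that vanishes for large $\rho$.
\item $\PP_\tau$ is the restriction to $\Loop$ of a M\"obius-invariant measure $\mu^\tau$ on the loops of modulus $\tau$.
\end{enumerate}
\end{cor}

\begin{proof}
For a fixed shape, $\gamma$ and $\phi$ depend continuously on $\tau$ in the uniform topology. The density in the definition of $\PP_\tau$ is continuous in $\tau$ and locally bounded. So an identity between integrals of bounded continuous functions that holds for $\zeta$-almost every $\tau$ holds for every $\tau$. This proves (1).

In the same way, let $\mathsf m$ be a M\"obius map of $\D$, and let $F$ be bounded, continuous, and zero unless the loop surrounds both $0$ and $\mathsf m(0)$. Then $\int F(\mathsf m\gamma)\,\dd\PP_\tau=\int F\,\dd\PP_\tau$. Hence the measures $\mathsf m_*\PP_\tau$ agree on overlaps, and they glue to $\mu^\tau$.
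\end{proof}

Thus $\PP_\tau$ is the unique version of the conditional law that is continuous in $\tau$.

\section{Schwarzian limit}

We now prove Theorem~\ref{thm:intro}. Put $N=-c/6$, so that $N\sim4/\kappa$ as $\kappa\to0$. All limits are taken as $\kappa\to0$ with $N\tau\to T$.

\subsection{Height of a loop}

Let $\gamma\subset\D$ surround $0$, and put $\ell(z)=\log(f^{-1}(z)/z)$. Then $\ell(0)=\rho$, and $\Re\ell\ge0$ on $\Omega$ by the Schwarz lemma. We view real trigonometric polynomials $V(x)$ as Laurent polynomials in $z=e^{ix}$, so that $\partial_x=iz\partial_z$. Writing $\CT$ for the constant term of a Laurent series, we define the \emph{height} of $\gamma$ by
$$H_\gamma(V)=N\Re\CT(V\ell).$$
In particular, $H_\gamma(1)=N\rho$.

\begin{lem}\label{lem:linear}
Let $\xi$ and $V$ be real trigonometric polynomials, and let $v=iz\xi$. Uniformly over the loops with $\rho\le1$, we have $H_\gamma(V)=O(N\rho)$ and
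\begin{align*}
\delta_vH_\gamma(V)&=H_\gamma(\xi V'+2\xi'V)+O(N\rho^2),\\
\frac c6\Re\Res\big(v\,\Sc[f^{-1}]\big)&=-H_\gamma(\xi'''+\xi')+O(N\rho^2).
\end{align*}
If $N\to\infty$ and $N\rho$ stays bounded, every limit point of $H_\gamma$ is a positive measure on the circle.
\end{lem}

\begin{proof}
By Koebe's theorem, $\Omega$ contains the disc of radius $1/11$. Since $\Re\ell\ge0$, we have $\ell=O(\rho)$ on $|z|\le1/15$. We compute constant terms on the circle $|z|=1/20$, which gives the first bound.

By \eqref{eq:DS}, $\delta_vf^{-1}=-v\,\partial_zf^{-1}+\tilde v\circ f^{-1}$. Here $\tilde v=iz\tilde\xi$, and $\tilde\xi$ is a real trigonometric polynomial of degree at most that of $\xi$. It depends smoothly on finitely many coefficients of $\ell$ and equals $\xi$ when $\ell=0$. So $\tilde\xi-\xi=O(\rho)$, and
$$\delta_v\ell=-i\xi\,(1+z\partial_z\ell)+i\tilde\xi(ze^\ell)=i(\tilde\xi-\xi)+\xi'\ell-\xi\,\partial_x\ell+O(\rho^2).$$
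The constant term of $iV(\tilde\xi-\xi)$ is imaginary. Integrating by parts gives the first formula. The second follows in the same way from
$$z^2\Sc[f^{-1}]=z^2\partial_z^3(z\ell)+O(\rho^2)=i(\partial_x^3+\partial_x)\ell+O(\rho^2).$$

If $\rho\to0$, then $f\to\mathrm{id}$ locally uniformly, and $\Omega$ eventually contains any compact subset of $\D$. A limit of $N\ell$ is thus holomorphic in $\D$ with nonnegative real part, and Herglotz's theorem applies.
\end{proof}

The height is defined from the inside of the loop, while $\phi$ is defined from the outside. The next lemma compares the two. Write $\phi(\theta)=\theta+\sum_k\phi_ke^{ik\theta}$, and put
$$\Delta(\gamma)=\frac\rho\tau-\|\phi'\|^2 .$$

\begin{lem}\label{lem:energy}
We have
$$\Delta(\gamma)\ge\sum_{k\ne0}k^2|\phi_k|^2\Big(\frac{\sinh2k\tau}{2k\tau}-1\Big)\ge0 .$$
\end{lem}

\begin{proof}
We measure areas with $|z|^{-2}\dd^2z$. By Stokes' formula, for small $\epsilon$ the area of $\Omega\setminus\epsilon\D$ is $-2\pi\rho-2\pi\log\epsilon+\pi\sum_k|\lambda_k|^2$, with $\lambda_k$ as in Lemma~\ref{lem:kernel}. So the area of $\D\setminus\overline\Omega$ is at most $2\pi\rho$.

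Since $\Phi(e^{iw})=e^{i\phi(w)}$ for $0\le\operatorname{Im}w<\tau$, the same area equals
$$\int_0^\tau\!\!\int_0^{2\pi}|\phi'(\theta+iy)|^2\,\dd\theta\,\dd y=2\pi\tau\Big(1+\sum_{k\ne0}k^2|\phi_k|^2\,\frac{\sinh2k\tau}{2k\tau}\Big),$$
where we used $|\phi_{-k}|=|\phi_k|$.
\end{proof}

\subsection{Limit of the integration by parts formula}

\begin{prop}\label{prop:weighted}
Let $\beta>0$. The image of $Ne^{-\beta N\rho}\,\PP_\tau$ under $(\phi,\Delta)$ converges weakly on $W^{1,2}\times\R$ to the image of $e^{-\beta H_\phi(1)}\M_T$ under $(\phi,0)$.
\end{prop}

For $\beta=\frac12$, the limit is $e^{-T/2}\,\mathbb W_T$.

\begin{proof}
\emph{Step 1: compactness.} By Theorems~\ref{thm:exact} and~\ref{thm:thickness}, and since $N\sin\omega_0/\omega_0\to1$, we have for every $\beta>0$
\begin{equation}\label{eq:mass}
N\int e^{-\beta N\rho}\,\dd\PP_\tau\longrightarrow e^{-\beta T}\frac{\pi\sqrt{1-2\beta}}{\sin(\pi\sqrt{1-2\beta})}.
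\end{equation}
This is the right-hand side of \eqref{eq:S2}.

Let $M_\kappa$ be the image of $N\PP_\tau$ under $(H_\gamma,\phi)$. We give $H$ the topology of convergence on trigonometric polynomials, and $\phi$ the uniform topology. By Lemmas~\ref{lem:linear} and~\ref{lem:energy}, the pairs with $H_\gamma(1)\le R$ stay in a compact set as $\kappa\to0$. Together with \eqref{eq:mass}, this gives a subsequence and a measure $M$ such that
$$e^{-\beta H(1)}M_\kappa\to e^{-\beta H(1)}M\quad\text{weakly, for every }\beta>0.$$
For $M$-almost every pair, $H$ is a positive measure, $\phi$ is nondecreasing of degree one, and, by lower semicontinuity,
\begin{equation}\label{eq:ineq}
T\|\phi'\|^2\le H(1).
\end{equation}

\emph{Step 2: change of variables.} Let smooth circle diffeomorphisms act by
$$\psi\cdot(H,\phi)=(\psi H,\psi\circ\phi),\qquad(\psi H)(V)=H(\psi'^2\,V\circ\psi),$$
and let $\delta_\xi$ be the corresponding action of a vector field $\xi$. Call $F$ \emph{cylindrical} if it is a smooth function of finitely many $H(V_j)$ and $e^{i\phi(\theta_j)}$, and vanishes for large $H(1)$.

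First let $\xi$ and the $V_j$ be trigonometric polynomials. We insert Lemma~\ref{lem:linear} into Corollary~\ref{cor:every}(1). On the support of $F$, the errors are $O(1/N)$ and the masses of the $M_\kappa$ are bounded. In the limit,
\begin{equation}\label{eq:limitIBP}
\int\big(\delta_\xi F+H(\xi'''+\xi')\,F\big)\,\dd M=0 .
\end{equation}
As $H$ is now a measure, approximation extends \eqref{eq:limitIBP} to smooth $\xi$ and $V_j$.

Join the identity to $\psi$ by a smooth path $\psi_t$, and put $F_t=F(\psi_t\cdot(H,\phi))\,e^{H(\Sch\psi_t)}$. This function is cylindrical. The chain rule $\Sch(\psi\circ\chi)=\chi'^2(\Sch\psi)\circ\chi+\Sch\chi$ gives
$$\partial_tF_t=\delta_{\xi_t}F_t+H(\xi_t'''+\xi_t')F_t,\qquad\xi_t=\partial_t\psi_t/\psi_t' .$$
So $\int F_t\,\dd M$ is constant. Cylindrical functions determine these measures, so for all measurable $F\ge0$,
\begin{equation}\label{eq:cov}
\int F(\psi\cdot(H,\phi))\,e^{H(\Sch\psi)}\,\dd M=\int F\,\dd M .
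\end{equation}
By \eqref{eq:S1}, the image of $\M_T$ under $(H_\phi,\phi)$ satisfies the same identity.

\emph{Step 3: the law of $H$.} We use the classical reduction of Hill's equation to constant coefficients; compare the uniqueness theorem in \cite{BLW}. Let $V>\frac12$ be smooth and periodic. The equation $y''=\frac12(V-\frac12)y$ has positive solutions $y_\pm$ with $y_\pm(x+2\pi)=e^{\pm\pi a}y_\pm(x)$ for some $a>0$. Then $\psi=a^{-1}\log(y_+/y_-)$ is a circle diffeomorphism, and
$$\Sc\psi-\frac{a^2}2\psi'^2=\Sc[y_+/y_-]=\frac12-V.$$
In other words, $V=\beta\psi'^2-\Sch\psi$ with $\beta=(1+a^2)/2$. By \eqref{eq:cov}, \eqref{eq:mass}, \eqref{eq:S2} and \eqref{eq:S1},
$$\int e^{-H(V)}\dd M=\int e^{-\beta H(1)}\dd M=\int e^{-\beta H_\phi(1)}\dd\M_T=\int e^{-H_\phi(V)}\dd\M_T .$$
These Laplace functionals determine the law. So $H$ under $M$ is distributed as $H_\phi$ under $\M_T$. In particular, $M$-almost everywhere, $H$ has a positive continuous density $\mathsf h$ with respect to $\dd x/2\pi$, and
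\begin{equation}\label{eq:length}
\int_0^{2\pi}\frac T{\mathsf h(x)}\,\dd x=2\pi .
\end{equation}

\emph{Step 4: identification of $\phi$.} By \eqref{eq:cov}, the action of a smooth $\psi$ preserves $M$-null sets. Hence \eqref{eq:ineq} implies that, almost everywhere,
$$T\|(\psi\circ\phi)'\|^2\le H(\psi'^2)$$
for all $\psi$ in a countable $C^1$-dense set. By continuity it then holds for all $C^1$ diffeomorphisms. By \eqref{eq:length}, we may take $\psi'=T/\mathsf h$, and the right-hand side becomes $T$. So $(\psi\circ\phi)'$ has mean $1$ and norm at most $1$, which forces it to equal $1$.

Therefore $H=H_\phi$, and $H$ determines $\phi$ up to a rotation of $\theta$. Both $M$ and $\M_T$ are invariant under these rotations. By Step~3, $M$ is the image of $\M_T$ under $(H_\phi,\phi)$. In particular, it does not depend on the subsequence.

Finally, normalize the measures $e^{-\beta H(1)}M_\kappa$ and use a Skorokhod coupling. Almost surely, $\phi_\kappa\to\phi$ uniformly and $\rho/\tau\to H(1)/T=\|\phi'\|^2$. By Lemma~\ref{lem:energy}, $\limsup\|\phi_\kappa'\|\le\|\phi'\|$. Hence $\phi_\kappa\to\phi$ in $W^{1,2}$ and $\Delta\to0$.
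\end{proof}

\subsection{Convergence of the centered loop}

Proposition~\ref{prop:weighted} concerns loops that are already nearly centered, and these have probability of order $1/N$. It remains to show that their M\"obius images carry almost all of the mass. Let $A(\gamma)$ be the hyperbolic area inside $\gamma$, and put
$$\err(\gamma)=\tau^{-1}\big\|\gamma-(1-\tau\phi')e^{i\phi}\big\| .$$

\begin{lem}\label{lem:geometry}
Consider a sequence of loops around $0$ with $\tau\to0$ and $\Delta\to0$. Suppose that $\phi$ converges in $W^{1,2}$ to a $C^1$ diffeomorphism $\phi_*$. Then $\liminf\tau A\ge2\pi$ and $\err(\gamma^\circ)\to0$.
\end{lem}

\begin{proof}
For real $x$, both $\int_0^1(e^{-xt}-1)^2\dd t$ and $x^{-2}(e^{-x}-1+x)^2$ are bounded by a constant times $\sinh(2x)/(2x)-1$. By Parseval's identity and Lemma~\ref{lem:energy},
\begin{equation}\label{eq:taylor}
\int_0^1\|\phi'(\cdot+i\tau t)-\phi'\|^2\,\dd t\to0,\qquad\|\phi(\cdot+i\tau)-\phi-i\tau\phi'\|=o(\tau).
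\end{equation}

In the coordinates $z=e^{i(x+iy)}$, the hyperbolic area is $\dd x\,\dd y/\sinh^2y$. Let $Y(x)$ be the Lebesgue measure of the set of $y>0$ with $z\notin\overline\Omega$. The function $1/\sinh^2y$ is decreasing, and SLE loops have zero area. Hence
$$A\ge\int_0^{2\pi}(\coth Y-1)\,\dd x\ge\int_0^{2\pi}\frac{\dd x}Y-2\pi .$$
With $\chi=(\phi_*^{-1})'$, we have $\tau/Y\ge2\chi-\chi^2Y/\tau$ and $\int_0^{2\pi}2\chi=4\pi$. By the first part of \eqref{eq:taylor},
\begin{align*}
\frac1\tau\int_0^{2\pi}\chi^2Y\,\dd x&=\int_0^1\!\!\int_0^{2\pi}\chi\big(\Re\phi(\theta+i\tau t)\big)^2|\phi'(\theta+i\tau t)|^2\,\dd\theta\,\dd t\\
&\longrightarrow\int_0^{2\pi}\chi(\phi_*)^2\phi_*'^2\,\dd\theta=2\pi .
\end{align*}
This proves the first claim.

The barycenters converge, so the centering maps $\mathsf m$ stay in a compact set. The functions $G(w)=\mathsf m(e^{iw})$ thus have uniformly bounded first and second derivatives on $\operatorname{Im}w\ge0$. We have
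$$\gamma^\circ(\theta)=G(\phi(\theta+i\tau)),\qquad\big(1-\tau(\phi^\circ)'\big)e^{i\phi^\circ}=G(\phi)+i\tau\phi'G'(\phi).$$
By the second part of \eqref{eq:taylor}, $\err(\gamma^\circ)\le o(1)+C\|\min(\phi',\tau\phi'^2)\|$. This tends to $0$ because $\phi'$ converges in $L^2$.
\end{proof}

\begin{thm}\label{thm:main}
Under $\PP_\tau$, the law of $\phi^\circ$ converges weakly on $W^{1,2}$ to $\mathbb S_T$, and $\err(\gamma^\circ)\to0$ in probability.
\end{thm}

\begin{proof}
Let $\dd\mathsf m$ be the bi-invariant Haar measure on the M\"obius group of $\D$ for which $\mathsf m(0)$ is distributed as hyperbolic area. Then $A(\gamma)=\int\mathbf 1_{\{\gamma\text{ surrounds }\mathsf m(0)\}}\dd\mathsf m$. For M\"obius-invariant $F\ge0$, Corollary~\ref{cor:every}(2) gives
$$\int F\,A\,\varpi(\bary(\phi))\,\dd\mu^\tau=\int F\Big(\int\varpi\big(\mathsf m(\bary(\phi))\big)\,\dd\mathsf m\Big)\dd\PP_\tau=\int F\,\dd\PP_\tau .$$
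So $\gamma^\circ$ has the same law, up to a rotation, under $\PP_\tau$ and under $A\,\varpi(\bary(\phi))\,\mu^\tau$. Both laws are rotation invariant, so they are equal.

Let $F\ge0$ be bounded and continuous on $W^{1,2}\times\R$. Discarding the loops that do not surround $0$, we obtain
$$\int F(\phi^\circ,\err(\gamma^\circ))\,\dd\PP_\tau\ge\int F(\phi^\circ,\err(\gamma^\circ))\,\frac{\tau A}{N\tau}\,\varpi(\bary(\phi))\,e^{N\rho}\cdot Ne^{-N\rho}\,\dd\PP_\tau .$$
We apply Proposition~\ref{prop:weighted} with $\beta=1$, a Skorokhod coupling, Lemma~\ref{lem:geometry} and Fatou's lemma. This gives
\begin{align*}
\liminf\int F(\phi^\circ,\err(\gamma^\circ))\,\dd\PP_\tau&\ge\frac{2\pi}T\int F(\phi^\circ,0)\,\varpi(\bary(\phi))\,\dd\M_T\\
&=\int F(\phi,0)\,\dd\mathbb S_T .
\end{align*}
By \eqref{eq:S3}, $\mathbb S_T$ has total mass $1$. Applying the inequality also to $\sup F-F$ proves the convergence.
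\end{proof}

\begin{cor}\label{cor:bilocal}
For any finite family of pairs of distinct angles $(\theta_1,\theta_2)$, the bilocal observables
$$\frac{\phi'(\theta_1)\,\phi'(\theta_2)}{4\sin^2\big((\phi(\theta_1)-\phi(\theta_2))/2\big)}$$
under $\PP_\tau$ converge jointly in law to those under $\mathbb S_T$.
\end{cor}

\begin{proof}
These observables are M\"obius invariant, so we may replace $\phi$ by $\phi^\circ$. Their joint law does not change if we shift all angles by one independent uniform angle $U$. In a Skorokhod coupling for Theorem~\ref{thm:main}, convergence in $W^{1,2}$ implies that $\phi^\circ(\theta+U)$ and $(\phi^\circ)'(\theta+U)$ converge in probability for each $\theta$.
\end{proof}

\end{document}
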